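\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\lineal}{lineal}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathrm M}

\begin{document}

\title{Abundance and boundedness for closed tropical manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14T10, 14T20, 05B35, 53C15}

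\begin{abstract}
We prove a structure theorem for compact K\"ahler tropical manifolds without boundary. A finite cover of such a manifold is a flat torus bundle over a manifold with ample canonical divisor, and it is isogenous to a product in the projective case. We then show that the manifolds with ample canonical divisor of given dimension and volume form finitely many polyhedral families, and that every connected loop-free matroid occurs at a vertex of such a manifold.
\end{abstract}

\maketitle

\section{Introduction}
\renewcommand*{\thethm}{\Alph{thm}}

The classification of compact tropical curves rests on two facts. The first is that a compact tropical curve without boundary either is a circle or has an ample canonical divisor. The second is that curves of the latter kind with a given canonical degree fall into finitely many combinatorial types, each parametrized by a cone of edge lengths. These facts are the starting point for the moduli theory of tropical curves \cite{MZ08,BMV11}.

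We call a tropical manifold $X$ \emph{closed} if it is compact, connected, and boundaryless. In any dimension, $X$ has a canonical cycle \cite{Sha15,LRS23}. The duality between cycles and cocycles \cite[Theorem B]{GS21} turns it into a Cartier divisor $K_X$, which can be pulled back and intersected with itself. Both facts therefore make sense in every dimension. Their proofs for curves do not carry over, because the edges are replaced by affine manifolds with corners. These can have infinite holonomy, and there are infinitely many ways to glue them.

Our first main result is the tropical analogue of the abundance conjecture for closed manifolds, together with a description of the Iitaka fibration. We say that $X$ is \emph{canonically polarized} if it is closed and $K_X$ is ample. The positivity notions are defined in \S\ref{subsec:potentials}.

\begin{thm}[= Theorem \ref{thm:structure}]\label{thm:A}
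Let $X$ be a closed K\"ahler tropical manifold. Then $X$ has a finite cover $X'$ that is a flat principal torus bundle $q\colon X'\to Y$ over a canonically polarized tropical manifold $Y$, and
\[
K_{X'}=q^*K_Y \ .
\]
If $X$ is projective, there is an isogeny $X'\to A\times Y$, where $A$ is a tropical abelian variety.
\end{thm}

When $X$ is a topological manifold, this is the theorem of Cheng and Yau \cite{CY82} that a compact K\"ahler affine manifold with parallel volume is covered by a torus. We apply their theorem to the smallest strata of $X$. A convexity argument then spreads the resulting tori over all of $X$, and the balancing condition prevents their periods from varying.

\medskip

Theorem \ref{thm:A} reduces the classification to tori and canonically polarized manifolds. Among closed K\"ahler manifolds of dimension $d\geq 1$, the latter are exactly those whose \emph{volume} $\vol(X)=\deg(K_X^d\cdot[X])$ is positive (Corollary \ref{cor:big}). Our second main result is that they have moduli of finite type.

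\begin{thm}[= Theorem \ref{thm:bounded}]\label{thm:B}
Let $d,v\geq1$. The isomorphism classes of canonically polarized tropical manifolds of dimension $d$ and volume $v$ are parametrized, through their edge lengths, by a finite disjoint union of quotients of relatively open rational polyhedral cones by finite groups.
\end{thm}

The volume bounds the number of vertices and the matroids at the vertices. For $d\geq2$ this does not suffice, since the polygons of all Hirzebruch surfaces have the same corners. We bound the shapes of the cells by showing that a very skew polygon would produce a cycle of edges of increasing lengths.

Finally, compactness puts no restriction on the local structure. In particular, the families in Theorem \ref{thm:B} involve matroids that are not realizable over any field.

\begin{thm}[= Theorem \ref{thm:existence}]\label{thm:C}
Let $\M$ be a loop-free matroid. Then the tropical linear space $L_\M$ is a local cone of a closed submanifold $X$ of a tropical abelian variety. If $\M$ is connected, then $X$ is canonically polarized.
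\end{thm}

We make no claim about tropical manifolds with boundary, whose canonical cycles have negative terms at infinity.

\medskip

\noindent{\em Related work.}
Theorem \ref{thm:A} is modeled on the structure theory of K\"ahler manifolds with nef cotangent bundle, proposed by Wu and Zheng \cite{WZ02} and developed by H\"oring \cite{Hor13}. Theorem \ref{thm:B} is a counterpart of Matsusaka's boundedness theorem \cite{Mat72}. These results do not apply here, as a tropical manifold need not come from an algebraic variety. Tropical surfaces were studied in \cite{Sha15}, and Chern classes in all dimensions in \cite{LRS23}.

Several of our tools are borrowed. Section \ref{sec:sheets} adapts ideas of Koszul, Vey, and Shima \cite{Vey70,Shi07} to manifolds with corners. The cover that makes the torus action free is that of Conner and Raymond \cite{CR71}. The relation between canonical divisors and base polytopes is familiar from hyperplane arrangements \cite{HKT06}. The construction for Theorem \ref{thm:C} is a periodic variant of Speyer's observation that arbitrary matroids occur in subdivisions of hypersimplices \cite{Spe08}.

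\section{Preliminaries}
\renewcommand*{\thethm}{\arabic{section}.\arabic{thm}}

\subsection*{Notation}
We use the terminology of \cite{GS21}. A boundaryless tropical manifold $X$ carries a sheaf $\Aff_X$ of affine functions with integer slopes, which we call \emph{integral affine}. Near each point $x$ it is isomorphic to a neighborhood of $0$ in a tropical linear space $\LC_xX$. An \emph{affine} function may have real slopes. A \emph{geodesic} is a path that is affine in charts. A \emph{cover} is a connected topological covering space with the induced structure. Our sign convention is that convex functions have effective divisors.

\subsection{Tropical linear spaces}
Let $\M$ be a loop-free matroid of rank $r$ on a set $E$. Let $\widetilde L_\M\subseteq\R^E$ be the set of those $w$ whose minimum on every circuit is attained at least twice, and let $L_\M=\widetilde L_\M/\R\mathbf 1$. It has dimension $r-1$. The support function of the base polytope of $\M$ is
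\[
h_\M(w)=\max_{B\text{ basis}}\ \sum_{e\in B}w_e \ .
\]
The bases attaining the maximum form a matroid $\M_w$. We need the following facts.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} The set $\widetilde L_\M$ is the support of a subfan of the normal fan of the base polytope, and its local cone at $w$ is $\widetilde L_{\M_w}$. See \cite{FS05} and \cite[Lemma 2.2]{FR13}.
\item\label{L2} The lineality space $\lineal(\widetilde L_\M)$ is spanned by the indicator vectors of the connected components of $\M$ \cite[Lemma 2.3]{FR13}. Equivalently, it consists of the $w$ that are constant on the base polytope.
\item\label{L3} A conical rational polyhedral set $L$ is a tropical linear space if and only if $L/\lineal(L)$ is one \cite[Lemma 3.2]{GS21}.
\item\label{L4} The convex hull of $L_\M$ is a linear space. Indeed, the indicator vectors of the flats of rank one lie in $\widetilde L_\M$, generate its linear span, and sum to $\mathbf 1$.
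\end{enumerate}

We call the cones in \ref{L1}, and their images in $L_\M$, the \emph{coarse cones}. By \ref{L1} and \ref{L2}, the relative interiors of the $j$-dimensional coarse cones of $L_\M$ are the connected components of $\{w\mid\dim\lineal(\LC_wL_\M)=j\}$. So they depend only on the set $L_\M$.

\subsection{Strata, sheets, and the canonical divisor}
Let $X$ be a closed tropical manifold of dimension $d$. Its \emph{strata} are the connected components of the sets on which $\dim\lineal(\LC_xX)$ takes a given value. Strata of dimension $0$ and $1$ are called \emph{vertices} and \emph{edges}.

Let $X^\nu$ be the set of pairs $(x,\sigma)$, where $x\in X$ and $\sigma$ is a maximal coarse cone of $\LC_xX$. Over a small chart centered at $x$, it is a disjoint union of neighborhoods of $0$ in these cones. This makes $X^\nu$ a compact space with charts in $d$-dimensional convex rational polyhedral cones and integral affine transition maps. The map $X^\nu\to X$ is a finite covering over each stratum. We call the connected components of $X^\nu$ the \emph{sheets} of $X$.

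For a fixed element $e_0\in E$, the function $\kappa_\M(w)=h_\M(w)-rw_{e_0}$ descends to a convex function on $\R^E/\R\mathbf 1$.

\begin{lem}\label{lem:canonical}
There is a Cartier divisor $K_X$ that is represented by $\kappa_\M$ in every chart with values in $L_\M$. The cycle $K_X\cdot[X]$ has weight $n-2$ along each stratum of codimension one and valence $n$. Near any point $x$, a local equation of $K_X$ differs by an affine function from a function that vanishes on the stratum of $x$ and is positive elsewhere.
\end{lem}

\begin{proof}
The function $\kappa_\M$ is linear on the coarse cones, and for small $u$ we have $h_\M(w+u)=h_\M(w)+h_{\M_w}(u)$. Let $w$ lie in a stratum of codimension one and valence $n$. Then $\M_w$ has one component of rank two, with $n$ parallel classes, and its other components have rank one. The indicator vectors of the $n$ classes are the lattice normal vectors at $w$. The function $h_{\M_w}$ is $1$ on each of them and $2$ on their sum, so the weight is $n-2$.

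This weight does not depend on the chart. On a tropical manifold, a cocycle is determined by its product with the fundamental cycle \cite[Theorem B]{GS21}, which in degree one goes back to \cite{Fra13}. Hence the functions $\kappa_\M$ glue to a Cartier divisor.

For the last claim, take $\LC_xX=L_\M$ and a point $p$ in the relative interior of the base polytope. By \ref{L2}, the nonnegative function $h_\M-\langle p,\cdot\rangle$ vanishes exactly on the lineality space.
\end{proof}

\subsection{Potentials and tori}\label{subsec:potentials}
A \emph{potential} $\phi$ on $X$ consists of continuous functions $\phi_i$ on the members of an open cover, with affine differences on the overlaps. It is \emph{integral} if the differences are integral affine.

A \emph{decomposition into polytopes} is a finite partition of $X$ into cells of the following kind. For each cell $S$ there is a polytope $P_S$ and a map $P_S\to X$, affine in charts, that sends the relative interior of $P_S$ homeomorphically onto $S$ and the relative interior of each face onto a cell.

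\begin{defn}\label{def:positive}
A potential $\phi$ is \emph{positive} if it satisfies one of the following conditions.
\begin{enumerate}[label=\alph*)]
\item In charts, each $\phi_i$ is locally the restriction of a strictly convex function on an open subset of the ambient vector space.
\item There is a decomposition into polytopes on whose cells $\phi$ is affine, and near each point $x$ there is an affine function $a$ such that $\phi_i-a$ vanishes on the cell of $x$ and is positive elsewhere.
\end{enumerate}
We call $X$ \emph{K\"ahler} if it has a positive potential, and \emph{projective} if it has a positive integral potential. A Cartier divisor is \emph{ample} if its local equations form a positive potential.
\end{defn}

Condition a) includes the smooth K\"ahler potentials of \cite{CY82}, and condition b) is the piecewise linear strict convexity used in \cite{AP20}. We will only use what they have in common. To measure lengths, we patch the Euclidean metrics of finitely many charts with a partition of unity.

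\begin{lem}\label{lem:positive}
A positive potential $\phi$ on a closed tropical manifold is locally Lipschitz and convex along geodesics. There is an $R>0$ such that $\phi$ is not affine along any geodesic of length at least $R$.
\end{lem}

\begin{proof}
This is clear in case a). In case b), $\phi$ is piecewise affine, and its restriction to a geodesic has a local supporting line at every interior point. So the restriction is convex. If it is affine, then near each interior point the function $\phi_i-a$ is affine, nonnegative, and zero at that point, so it vanishes. The interior of the geodesic therefore stays in one cell $S$, and it comes from a segment of $P_S$. Such geodesics have bounded length.
\end{proof}

We will repeatedly use the following observation. If a polytope, or its relative interior, finitely covers a space by a local affine isomorphism, then the covering is trivial. Indeed, the deck transformations are affine, so they fix the barycenter.

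\begin{lem}\label{lem:polytopes}
If all sheets of $X$ are polytopes, then the strata form a decomposition into polytopes and $K_X$ is ample.
\end{lem}

\begin{proof}
The relative interior of a face of a sheet finitely covers a stratum, so it maps isomorphically onto it. Every stratum arises in this way. Ampleness now follows from Lemma \ref{lem:canonical}.
\end{proof}

A \emph{tropical torus} is a quotient $T=V/\Lambda$, where $V$ is a real vector space with an integral structure $V_\Z$, and $\Lambda\subset V$ is a second lattice. It is a \emph{tropical abelian variety} if some positive definite symmetric form on $V$ is integer valued on $\Lambda\times V_\Z$ \cite{MZ08}.

A \emph{principal torus bundle} is the quotient map by a free action of a torus $T$ that is given in charts by translations, compatibly with the integral structures. It is \emph{flat} if there is a $V$-valued one-form that is locally the differential of an affine map and restricts to the identity on $V$. An \emph{isogeny} is a morphism that is a finite topological covering and is given in charts by affine isomorphisms with rational linear part.

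\section{The sheets of a K\"ahler manifold}\label{sec:sheets}

Throughout this section, $P$ is a sheet of a closed K\"ahler tropical manifold of dimension $d$. Let $\widetilde P$ be its universal cover, with deck group $\Gamma$ and developing map $D\colon\widetilde P\to\R^d$. Near a point $p$, the map $D$ identifies $\widetilde P$ with a neighborhood of $D(p)$ in $D(p)+C_p$, for a convex rational polyhedral cone $C_p$.

Since $P$ is compact, closed balls in $\widetilde P$ are compact. Since $\widetilde P$ is simply connected, a positive potential lifts to a single function $\phi\colon\widetilde P\to\R$, and $\phi\circ\gamma-\phi$ is affine for every $\gamma\in\Gamma$.

\subsection{Convexity of the universal cover}

\begin{lem}\label{lem:convex}
The map $D$ is a homeomorphism onto a convex set $\Omega\subseteq\R^d$.
\end{lem}

\begin{proof}
For a geodesic $c\colon[a,b]\to\widetilde P$, let $g=\phi\circ c$ and define
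\[
\mathcal E(c)=(b-a)\big(g'(b-)-g'(a+)\big)\ .
\]
This number is invariant under $\Gamma$ and under affine reparametrization. As $g$ is convex, $\mathcal E(c)$ is at least the sum of the values of $\mathcal E$ on non-overlapping pieces of $c$, and $g$ differs from its chord by at most $\mathcal E(c)$.

We claim that $\mathcal E$ has a positive lower bound $\delta$ on the geodesics of length $R$, with $R$ as in Lemma \ref{lem:positive}. Otherwise, take such geodesics $c_n\colon[0,1]\to\widetilde P$ with $\mathcal E(c_n)\to0$. After applying elements of $\Gamma$, they lie in a fixed compact set, on which our metric is comparable to the Euclidean one. A subsequence then converges to a geodesic of length $R$ along which $\phi$ is affine, a contradiction. It follows that a geodesic of length at least $nR$ has $\mathcal E\geq n\delta$.

Fix $x\in\widetilde P$, and let $G$ be the set of points that are joined to $x$ by a geodesic. Suppose that $y_n\in G$ converge to $y$, and let $c_n\colon[0,1]\to\widetilde P$ be geodesics from $x$ to $y_n$. Their velocities $D(y_n)-D(x)$ are bounded, and $\phi$ is Lipschitz near $x$ and $y$. So $\mathcal E(c_n)$ is bounded, and hence so are the lengths of the $c_n$. A subsequence converges to a geodesic from $x$ to $y$. Thus $G$ is closed.

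The set $G$ contains a neighborhood of $x$. Let $c\colon[0,1]\to\widetilde P$ be a geodesic from $x$ to $y\neq x$, with velocity $u$. The interior of a segment in a polyhedral cone lies in the relative interior of a single face. So at all interior points $p$ of $c$, the cone $C_p$ equals
\[
C=C_x+\R u=C_y+\R u\ .
\]
Let $y'$ be close to $y$, and put $w=D(y')-D(y)\in C_y$. Then $u+w\in C_x$, because $C$ is the local cone of $C_x$ at $u$. For $0\leq t\leq1$ we also have $tw\in C$ and $tw-(1-t)u\in C_y$. Hence the segment $t\mapsto D(x)+t(u+w)$ lifts to $\widetilde P$ through finitely many charts covering $c$, and $y'\in G$. Thus $G$ is open.

We conclude that any two points are joined by a geodesic. So $D$ is injective and its image $\Omega$ is convex. It also follows that $\Omega\subseteq D(p)+C_p$ for all $p$, so $D$ is open as a map to $\Omega$.
\end{proof}

From now on we identify $\widetilde P$ with $\Omega$. The group $\Gamma$ acts on it freely, properly, and cocompactly by integral affine maps.

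\subsection{Splitting off a polytope}
We use the following theorem, which combines \cite[\S2]{CY82} with Bieberbach's theorem; see also \cite{Del89}. A Riemannian metric on an affine manifold is \emph{Hessian} if it is locally the Hessian of a smooth function.

\begin{thm}[Cheng--Yau]\label{thm:CY}
Consider a compact connected affine manifold without boundary whose transition maps have determinant $\pm1$. If it has a Hessian metric, then it has a finite cover that is the quotient of an affine space by a lattice of translations.
\end{thm}

Choose $z\in\Omega$ such that $V=\lineal(C_z)$ has minimal dimension $k$. Note that $V$ is a rational subspace of $\R^d$.

\begin{lem}\label{lem:minimal}
We have $z+V\subseteq\Omega$. The stabilizer of $z+V$ in $\Gamma$ has a subgroup of finite index that acts on $z+V$ as a lattice of translations.
\end{lem}

\begin{proof}
We may assume $k>0$. Let $Z=\Omega\cap(z+V)$. For $p\in Z$ we have $C_p\subseteq C_z$, so $\lineal(C_p)=V$ by minimality. Thus $Z$ is open and convex in $z+V$. It is a connected component of the closed $\Gamma$-invariant submanifold $\{p\mid\dim\lineal(C_p)=k\}$ of $\Omega$. So the quotient of $Z$ by its stabilizer $\Gamma_Z$ is a compact integral affine manifold without boundary. By Theorem \ref{thm:CY}, it suffices to find a Hessian metric on it.

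Let $\mathcal A$ be the convex set of affine functions $a$ on $z+V$ with $a\leq\phi$ on $Z$. Their supremum equals $\phi$ on $Z$, and it is infinite outside the closure of $Z$. Suppose that all $a\in\mathcal A$ had the same derivative in some direction $u\neq0$. Then $Z$ would contain a full line in direction $u$ on which $\phi$ is affine. Such a line leaves every ball, which contradicts Lemma \ref{lem:positive}. So $\mathcal A$ has nonempty interior.

For $p$ in a compact subset of $Z$, there are $c,\epsilon>0$ with $a(p)\leq c-\epsilon|\nabla a|$ for all $a\in\mathcal A$. Therefore, the integral with respect to Lebesgue measure
\[
\psi(p)=\log\int_{\mathcal A}e^{a(p)}\,da
\]
defines a smooth function on $Z$. Its Hessian at $p$ is the covariance of $\nabla a$ for the probability density proportional to $e^{a(p)}$ on $\mathcal A$, so it is positive definite. Let $\gamma\in\Gamma_Z$, and write $\phi\circ\gamma=\phi+a_\gamma$. The map $a\mapsto a\circ\gamma-a_\gamma$ preserves $\mathcal A$ and the measure, so $\psi\circ\gamma=\psi+a_\gamma$. Hence the Hessian of $\psi$ descends to $Z/\Gamma_Z$.
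\end{proof}

\begin{prop}\label{prop:sheet}
Let $\pi\colon\R^d\to\R^d/V$ be the projection. Then $\Omega=\pi^{-1}(Q)$ for a polytope $Q$. Moreover, $\Gamma$ has a subgroup $\Gamma_0$ of finite index whose elements have the form
\[
\gamma(p)=p+\lambda_\gamma(\pi(p)) \ ,
\]
with $\lambda_\gamma\colon\R^d/V\to V$ affine. For each $y\in Q$, the vectors $\lambda_\gamma(y)$ form a lattice in $V$.
\end{prop}

\begin{proof}
If $k=d$, this is Lemma \ref{lem:minimal}, so assume $k<d$. Since $z+V\subseteq\Omega\subseteq z+C_z$, the lineality space of the closure of $\Omega$ is $V$. So $\Gamma$ preserves $V$, and the interior of $\Omega$ is $\pi^{-1}(Q^\circ)$ for an open convex set $Q^\circ$ containing no line. Because $V$ is rational, $\Gamma$ acts on $\R^d/V$ by integral affine maps. In particular, it preserves the volume there.

Consider the function
\[
\chi(y)=\int e^{-a(y)}\,da
\]
on $Q^\circ$, where $a$ runs over the affine functions that are nonnegative on $Q^\circ$. It is the restriction of the Koszul--Vinberg characteristic function of the cone over $Q^\circ$. So it is smooth, has positive definite Hessian, and tends to infinity at the boundary points of $Q^\circ$ \cite[\S I.3]{FK94}. It is $\Gamma$-invariant because $\Gamma$ preserves the volume.

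Thus $\chi\circ\pi$ defines a continuous map $P\to(0,\infty]$. As $P$ is compact, $\chi$ has a minimum, which is unique by strict convexity. The group $\Gamma$ fixes this point, and preserves both the Hessian of $\chi$ at this point and a lattice. It therefore acts on $\R^d/V$ through a finite group. By cocompactness, $Q=\pi(\Omega)$ is compact.

The kernel of this action stabilizes $z+V$. By Lemma \ref{lem:minimal}, it has a subgroup $\Gamma_0\cong\Z^k$ of finite index that acts on $z+V$ by translations. The elements of $\Gamma_0$ have the stated form. For $y\in Q$, the group $\Gamma_0$ acts freely and properly on the nonempty convex set $\Omega\cap\pi^{-1}(y)$ through the translations $\lambda_\gamma(y)$. These therefore form a lattice in $V$, and the convex set is all of $\pi^{-1}(y)$. Hence $\Omega=\pi^{-1}(Q)$. Now $Q$ is compact, convex, and locally polyhedral, so it is a polytope.
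\end{proof}

\section{Abundance on tropical manifolds}

In this section, $X$ is a closed tropical manifold with a positive potential $\phi$.

\subsection{The foliation by complete geodesics}
For $x\in X$, let $V_x\subseteq\lineal(\LC_xX)$ be the set of initial velocities of the geodesics through $x$ that are defined on all of $\R$ and stay in the stratum of $x$. Choose a point $(x,\sigma)$ of a sheet and lift it to $\Omega=\pi^{-1}(Q)$, as in Proposition \ref{prop:sheet}. The stratum of $x$ is covered by the preimage of the relative interior of a face of $Q$. Hence $V_x$ is the space $V$ of that proposition.

This holds for all $x$ and all $\sigma$. So $V_x$ is a rational subspace, and in a small chart centered at $x$ we have $V_y=V_x$ for all $y$. The spaces $V_x$ thus form a local system on $X$ with a parallel lattice. We denote its rank by $k$.

Fix $x$, write $V=V_x$, and choose an integral splitting $\LC_xX=V\times L'$. For a small neighborhood $U'$ of $0$ in $L'$, define
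\[
\eta\colon V\times U'\to X
\]
by following the geodesic from $(0,y)$ with velocity $s$ for unit time to obtain $\eta(s,y)$. The map $\eta$ is a local isomorphism. Indeed, this geodesic is covered by finitely many charts in which $V$ is constant and contained in the lineality space. So the chart at $x$ continues to a local isomorphism on a neighborhood of the segment $[0,s]\times\{y\}$. The continuation sends nearby segments to geodesics, so it agrees with $\eta$.

A \emph{period} at $x$ is the germ at $0$ of an affine map $\lambda\colon L'\to V$ such that
\[
\eta(s+\lambda(y),y)=\eta(s,y)
\]
for all $s\in V$ and all small $y$. It suffices to check this for small $s$, since a geodesic is determined by its germ.

\begin{lem}\label{lem:periods}
There are periods $\lambda_1,\dots,\lambda_k$ at $x$ whose values at $0$ form a basis of $V$.
\end{lem}

\begin{proof}
Let $\sigma$ be a maximal coarse cone of $\LC_xX$. Proposition \ref{prop:sheet} gives a lattice $\Lambda_\sigma\subset V$ with the following property. For $t\in\Lambda_\sigma$ there is a linear map $A_{t,\sigma}$ such that $\eta(s+t,y)=\eta(s-A_{t,\sigma}y,y)$ for small $(s,y)\in\sigma$. All these lattices lie in the discrete group of translations that leave $\eta(\cdot,0)$ invariant. So their intersection is again a lattice.

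Let $t$ lie in the intersection. As $\eta$ is a local isomorphism, we have $\eta(s+t,y)=\eta(H(s,y))$ near $0$ for a linear automorphism $H$ of $\LC_xX$. By the above, $H$ induces the identity on $V$ and on $L'$. So $H(s,y)=(s-Ay,y)$ for a single linear map $A$, and $\lambda(y)=t+Ay$ is a period.
\end{proof}

\subsection{Constancy of the periods}
The potential pulls back under $\eta(\cdot,0)$ to a convex function $\phi_x$ on $V_x$, which is well defined up to affine functions. If $t=\lambda(0)$ for a period $\lambda$, then $\phi_x(s+t)-\phi_x(s)$ is affine in $s$. Its slope $m_t$ is additive in $t$, and we have $m_t(t')=m_{t'}(t)$, since both are the same second difference of $\phi_x$. By Lemma \ref{lem:periods}, it follows that
\[
\phi_x(s)=\tfrac12\beta_x(s,s)+\text{linear}+\text{periodic}
\]
for a unique symmetric form $\beta_x$ on $V_x$, and that $m_t=\beta_x(t,\cdot)$.

The form $\beta_x$ is positive semidefinite by convexity. If $\beta_x(u,u)=0$, then the restriction of $\phi_x$ to $\R u$ is convex and within bounded distance of a linear function, so it is affine. Lemma \ref{lem:positive} then gives $u=0$. Hence $\beta_x$ is positive definite.

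Let $\lambda$ be a period at $x$, and let $\phi_i$ be a local potential near $x$. An affine function near a point of $V\times\{0\}$ extends uniquely to $V\times L'$. So we can continue $\phi_i\circ\eta$ to a function $\Phi$ on a neighborhood of $[0,\lambda(0)]\times\{0\}$ that locally differs from the pulled back potential by affine functions. Near $0$, the function
\begin{equation}\label{eq:mu}
\mu_\lambda(s,y)=\Phi(s+\lambda(y),y)-\Phi(s,y)
\end{equation}
is then affine. Its derivative with respect to $s$ is $\beta_{\eta(0,y)}(\lambda(y),\cdot)$. This covector is therefore independent of $y$.

\begin{prop}\label{prop:constant}
The forms $\beta_x$ are locally constant, and all periods are constant.
\end{prop}

\begin{proof}
Regard $\beta_x^{-1}$ as a map $V_x^*\to V_x$. Let $\lambda_1,\dots,\lambda_k$ be as in Lemma \ref{lem:periods}. We have just seen that $\beta^{-1}_{\eta(s,y)}$ sends a fixed basis of $V^*$ to $\lambda_1(y),\dots,\lambda_k(y)$. So $\beta^{-1}$ is an affine function in every small chart.

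The function $f(x)=\log\det\beta_x^{-1}$, computed in an integral basis of $V_x$, is well defined and continuous on $X$. Suppose that it attains its minimum at $x$. In a chart centered at $x$, write $\beta_u^{-1}=b_0+b_1(u)$ with $b_1$ linear. The derivative of $f$ in a direction $u\in\LC_xX$ is $\tr(b_0^{-1}b_1(u))$. This linear function is nonnegative on $\LC_xX$, so it vanishes by \ref{L4}. Hence the second derivative
\[
-\tr\big((b_0^{-1}b_1(u))^2\big)
\]
is nonnegative. As $b_0$ is positive definite and $b_1(u)$ is symmetric, this forces $b_1(u)=0$.

So $\beta$ and $f$ are constant near $x$. The set of minima of $f$ is thus open and closed, and it is all of $X$. Finally, a period $\lambda$ is constant because $\beta(\lambda(y),\cdot)$ is constant.
\end{proof}

\subsection{The structure theorem}

\begin{thm}\label{thm:structure}
Let $X$ be a closed K\"ahler tropical manifold. Then $X$ has a finite cover $X'$ that is a flat principal torus bundle $q\colon X'\to Y$ over a canonically polarized tropical manifold $Y$, and $K_{X'}=q^*K_Y$. If $X$ is projective, there is an isogeny $X'\to A\times Y$, where $A$ is a tropical abelian variety.
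\end{thm}

\begin{proof}
The monodromy of the local system $(V_x)_x$ preserves a lattice. By Proposition \ref{prop:constant} it also preserves a positive definite form $\beta$, so it is finite. After replacing $X$ by a finite cover, we may identify all $V_x$ with one space $V$. Then $V$ acts on $X$ by flowing along geodesics. This action is given in charts by translations, so its stabilizers are discrete.

By Lemma \ref{lem:periods} and Proposition \ref{prop:constant}, each point has a neighborhood on which some lattice in $V$ acts trivially. The lattices of two overlapping neighborhoods lie in a common stabilizer, so they are commensurable. Since $X$ is compact and connected, some lattice $\Lambda\subset V$ acts trivially on all of $X$. The torus $T=V/\Lambda$ acts with finite stabilizers.

Let $\lambda_1,\dots,\lambda_k$ now be a basis of $\Lambda$. Adding an affine function $a$ to $\phi_i$ changes the function $\mu_{\lambda_j}$ in \eqref{eq:mu} by the constant $da(\lambda_j)$. So the differentials $d\mu_{\lambda_j}$ are defined globally on $X$. The equations
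\[
\beta(\lambda_j,\alpha)=d\mu_{\lambda_j}\ ,\qquad 1\leq j\leq k\ ,
\]
define a $V$-valued one-form $\alpha$. It is locally the differential of an affine map, and it restricts to the identity on $V$.

Next we make the action free. The orbits define a homomorphism $o\colon\Lambda\to H_1(X;\Z)$. It is injective, because the integral of $\alpha$ over $o(\lambda)$ is $\lambda$. Since $H_1(X;\Z)$ is finitely generated, there are an integer $n\geq1$ and a homomorphism $h\colon H_1(X;\Z)\to\Lambda$ such that $h\circ o$ is multiplication by $n$. Let $X'$ be the finite cover associated to the kernel of $\pi_1(X)\to\Lambda/n\Lambda$. The action of $V$ lifts to $X'$.

Suppose that $t\in V$ fixes a point $x\in X$, and let $c_t$ be the resulting loop. We have $mt\in\Lambda$ for some $m\geq1$, and $m[c_t]=o(mt)$. So $h([c_t])=nt$, and $c_t$ lifts to a loop in $X'$ if and only if $t\in\Lambda$. Hence $T$ acts freely on $X'$.

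The quotient $Y=X'/T$ has charts in the cones $\LC_xX'/V$, so it is a closed tropical manifold by \ref{L3}. The form $\alpha$ shows that the bundle $q\colon X'\to Y$ is flat. Locally, $q$ is a projection $V\times L'\to L'$. It preserves the valences of the strata of codimension one, so $K_{X'}$ and $q^*K_Y$ have the same associated cycle. They are therefore equal \cite[Theorem B]{GS21}.

Every sheet of $Y$ is of the form $P/T$ for a sheet $P$ of $X'$. Apply Proposition \ref{prop:sheet} to $P$. The map $\Omega\to P/T$ factors through a local isomorphism $Q\to P/T$. This is a finite covering by a polytope, hence an isomorphism. So $K_Y$ is ample by Lemma \ref{lem:polytopes}.

Finally, assume that the potential is integral. Then the functions $\mu_{\lambda_j}$ are integral affine, and so $\beta$ is integer valued on $\Lambda\times V_\Z$. Identify $V^*$ with $\R^k$ by evaluating at $\lambda_1,\dots,\lambda_k$. A change of the local potential changes $(\mu_{\lambda_1},\dots,\mu_{\lambda_k})$ by an element of the dual lattice $V_\Z^*$. We obtain a morphism
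\[
\mu\colon X'\to A=V^*/V_\Z^* \ ,
\]
where $A$ has the integral structure $\Lambda^*$. The lattices $\beta(\Lambda)\subseteq V_\Z^*$ and $\beta(V_\Z)\subseteq\Lambda^*$ have finite index. So a multiple of $\beta^{-1}$ is integer valued on $V_\Z^*\times\Lambda^*$, and $A$ is a tropical abelian variety.

The linear part of $\mu$ on the orbits is the isomorphism $\beta\colon V\to V^*$. Hence the morphism $(\mu,q)\colon X'\to A\times Y$ is locally an affine isomorphism. By compactness, it is an isogeny.
\end{proof}

\begin{rem}
The K\"ahler hypothesis cannot be omitted. The quotient of $\R^2$ by the maps $(s,y)\mapsto(s+1,y)$ and $(s,y)\mapsto(s+y,y+1)$ is a closed tropical surface with trivial canonical divisor. Its linear holonomy is infinite, so no finite cover of it is a tropical torus.
\end{rem}

\section{Canonically polarized tropical manifolds}

\subsection{Local volumes}
Let $X$ be a closed tropical manifold of dimension $d\geq1$. Near any point, the local equation of $K_X$ is invariant under the lineality space, up to a linear function. So the $0$-cycle $K_X^d\cdot[X]$ is supported on the vertices. By \ref{L2}, the local cone at a vertex $x$ is $L_{\M_x}$ for a connected matroid $\M_x$, which we may take to be simple. Thus
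\begin{equation}\label{eq:volume}
\vol(X)=\sum_{x\text{ vertex}}\deg\big(\kappa_{\M_x}^d\cdot[L_{\M_x}]\big)\ .
\end{equation}

\begin{lem}\label{lem:volume}
Let $\M$ be a simple connected matroid of rank $r=d+1\geq2$ on $E$. Then
\[
\deg\big(\kappa_\M^d\cdot[L_\M]\big)\geq4^{-rd}\,(|E|-d)>0 \ .
\]
\end{lem}

\begin{proof}
Choose a basis $B$ of $\M$. As $\M$ is connected, the fundamental circuits of $B$ connect its elements \cite[\S4.3]{Oxl11}, and $r-1$ of these circuits suffice. So $\M$ has a connected restriction of rank $r$ on a set $E_0$ of at most $2r-1$ elements. Let $p_0\in\R^E$ be the average of the indicator vectors of the bases of this restriction, and let $c=4^{-r}$. If $\emptyset\neq S\subsetneq E_0$, then by connectedness one of these bases meets $S$ in fewer than $\rk(S)$ elements. Hence $\sum_{e\in S}p_{0,e}\leq\rk(S)-c$.

Let $p=(1-c/r)p_0$. Adding $c$ to any one coordinate of $p$ gives a nonnegative vector with coordinate sum $r$. By the above, its sum over any $S\subseteq E$ is at most $\rk(S)$. So this vector lies in the base polytope of $\M$, and
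\[
h_\M(w)\geq\langle p,w\rangle+c\max_e w_e \ .
\]
After subtracting a linear function from $\kappa_\M$, we therefore obtain a convex function $f\geq cg$, where $g(w)=\max_e w_e-w_{e_0}$.

The $1$-cycles $f^ig^{d-1-i}\cdot[L_\M]$ are effective by convexity, and the nonnegative function $f-cg$ has nonnegative degree on each of them. It follows that
\[
\deg(\kappa_\M^d\cdot[L_\M])\geq c^d\deg(g^d\cdot[L_\M])=c^d\,|\chi_\M(0)|\ ,
\]
where $\chi_\M$ is the characteristic polynomial and the equality is \cite[Proposition 9.5]{AHK18}. If $e$ is not a coloop, then $|\chi_\M(0)|=|\chi_{\M\setminus e}(0)|+|\chi_{\M/e}(0)|$. The last term is positive, because $\M/e$ is loop-free. Deleting the elements outside $B$ one at a time gives $|\chi_\M(0)|\geq1+|E|-r$.
\end{proof}

\begin{cor}\label{cor:big}
For a closed tropical manifold $X$ of dimension $d\geq1$, the following are equivalent:
\begin{enumerate}
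\item $K_X$ is ample,
\item all sheets of $X$ are polytopes,
\item $X$ is K\"ahler and has a vertex,
\item $X$ is K\"ahler and $\vol(X)>0$.
\end{enumerate}
\end{cor}

\begin{proof}
Conditions (3) and (4) are equivalent by \eqref{eq:volume} and Lemma \ref{lem:volume}. By Lemma \ref{lem:polytopes}, (2) implies (1) and (3).

Under (1) or (3), the manifold $X$ is K\"ahler, and we claim that all $V_x$ vanish. Under (3) this holds at the vertex, hence everywhere. Under (1) it follows from Lemma \ref{lem:positive}, because $K_X$ is affine on the strata and a nonzero period would give a closed geodesic in a stratum. By Proposition \ref{prop:sheet}, every sheet is then finitely covered by a polytope. This gives (2).
\end{proof}

\subsection{Boundedness}
Let $X$ be canonically polarized, of dimension $d\geq1$. By Corollary \ref{cor:big} and Lemma \ref{lem:polytopes}, each stratum $S$ is the relative interior of a polytope $P_S$. In this subsection, the length of an edge is its lattice length.

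The ends of the edges of $X$ correspond to the coarse rays $\rho$ of the local cones at the vertices. Let $u_\rho$ be the primitive generator of $\rho$, and let $L_\rho$ be the local cone of the vertex cone at $u_\rho$. Write $\bar\rho$ for the other end of the same edge. Parallel transport along the edge is an isomorphism
\[
\tau_\rho\colon L_\rho\to L_{\bar\rho}\qquad\text{with}\qquad\tau_\rho(u_\rho)=-u_{\bar\rho}\ .
\]

\begin{defn}
The \emph{type} of $X$ consists of the local cones at its vertices, the involution $\rho\mapsto\bar\rho$, and the maps $\tau_\rho$. An isomorphism of types is a bijection of the vertices, together with isomorphisms of their local cones, that respects these data.
\end{defn}

\begin{prop}\label{prop:types}
The canonically polarized tropical manifolds of dimension $d$ and volume $v$ have finitely many types, up to isomorphism.
\end{prop}

\begin{proof}
By \eqref{eq:volume} and Lemma \ref{lem:volume}, there are at most $v$ vertices, and their simple matroids have bounded size. So there are finitely many choices for the vertex cones and the involution. The cone $L_\rho/\R u_\rho$ has trivial lineality space. An isomorphism between two such cones is determined by the induced bijection of their coarse rays. So there are also finitely many choices for the maps
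\[
L_\rho/\R u_\rho\to L_{\bar\rho}/\R u_{\bar\rho}
\]
induced by the $\tau_\rho$. We fix all these choices, and let $C\geq1$ denote a sufficiently large constant depending only on them. For $d=1$ nothing remains to be chosen, so let $d\geq2$.

Let $\sigma$ be a two-dimensional coarse cone containing $\rho$, and let $\bar\sigma$ be the corresponding cone at the other end of the edge. Let $n_\sigma$ be the primitive generator of the image of $\sigma$ in $L_\rho/\R u_\rho$. Let $g_\sigma$ be the vector on the second ray of $\sigma$ that maps to $n_\sigma$, and define $g_{\bar\sigma}$ in the same way. The \emph{spread} $s_\sigma$ of the edge in direction $\sigma$ is defined by
\[
\tau_\rho^{-1}(g_{\bar\sigma})-g_\sigma=s_\sigma u_\rho\ .
\]
To interpret it, draw the polygon belonging to $\sigma$ in lattice coordinates, with the given edge as its horizontal bottom side. Then $s_\sigma$ is the initial rate at which the width of the polygon grows with the height.

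Two choices of $\tau_\rho$ differ by a shear $u\mapsto u+m(u)u_\rho$, for an integral linear function $m$ on $L_\rho/\R u_\rho$. The shear changes $s_\sigma$ by $\pm m(n_\sigma)$, and $m$ is determined by its values on the $n_\sigma$. It thus suffices to bound the spreads. We need two estimates.

The first compares the polygons at one edge. By \ref{L4}, we can fix positive integers $c_\sigma$ with $\sum c_\sigma n_\sigma=0$. Then $\sum c_\sigma g_\sigma=au_\rho$ and $\sum c_\sigma g_{\bar\sigma}=\bar au_{\bar\rho}$, where $a$ and $\bar a$ depend only on the fixed choices. Hence $\sum c_\sigma s_\sigma=-a-\bar a$. If $s^+$ denotes the maximum of $0$ and the spreads of the edge, then every spread of that edge satisfies
\begin{equation}\label{eq:balance}
s_\sigma\geq-C(1+s^+)\ .
\end{equation}

The second compares two sides of one polygon. A polygon has at most $C$ corners, since distinct corners correspond to distinct two-dimensional coarse cones at vertices. At each corner, the primitive edge directions have determinant at most $C$ in absolute value. If two adjacent sides have primitive directions $(i,j)$ and $(i',j')$ with $j,j'\geq1$, then $|i/j-i'/j'|\leq C$. So if the bottom side has spread $s$, the derivative of the width is at least $s-C^2$ at all heights. If $s>C^2$, the width is strictly increasing. The polygon then has a horizontal top side, which is strictly longer than the bottom side and has spread at most $-(s-C^2)$.

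We combine this with \eqref{eq:balance} at the top side. If an edge has a spread $s>C^2+C$, then some strictly longer edge has a spread of at least
\[
(s-C^2)/C-1\ .
\]
The manifold has at most $C$ edges. If $s$ exceeded a bound depending only on $C$, we could repeat this step $C$ times and obtain more than $C$ edges of strictly increasing lengths. So the spreads are bounded above, and by \eqref{eq:balance} they are also bounded below.
\end{proof}

\begin{thm}\label{thm:bounded}
Let $d,v\geq1$. The type and the edge lengths give a bijection from the set of isomorphism classes of canonically polarized tropical manifolds of dimension $d$ and volume $v$ onto a finite disjoint union
\[
\coprod_{\mathfrak t}\ \mathcal C_{\mathfrak t}/\operatorname{Aut}(\mathfrak t)\ ,
\]
where each $\mathcal C_{\mathfrak t}$ is a relatively open rational polyhedral cone and each $\operatorname{Aut}(\mathfrak t)$ is finite.
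\end{thm}

\begin{proof}
By Proposition \ref{prop:types}, it suffices to treat the type $\mathfrak t$ of one manifold $X$. An automorphism of $\mathfrak t$ is determined by its action on the coarse rays at the vertices, so $\operatorname{Aut}(\mathfrak t)$ is finite.

The vertices of the polytopes $P_S$ correspond bijectively to the pairs $(x,\sigma)$ of a vertex of $X$ and a coarse cone of $\LC_xX$. The edges at $(x,\sigma)$ correspond to the rays $\rho$ of $\sigma$. The map $\tau_\rho$ determines the other endpoint of such an edge, and it identifies the tangent spaces at the two endpoints. So the type determines the graph of each $P_S$, its edge directions, its normal fan, and the identifications of its faces. Together with the edge lengths, it determines the polytopes themselves.

An isomorphism of types that preserves the edge lengths therefore induces a cellwise affine homeomorphism. On the local cone along a stratum $S$, this map is the restriction of the given linear isomorphism at any vertex of $P_S$. So it is an isomorphism of tropical manifolds. Conversely, an isomorphism of manifolds preserves the strata, and hence the type and the edge lengths.

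Let $\mathcal C_{\mathfrak t}$ be the set of positive length functions on the edges for which every two-dimensional $P_S$, with its given edge directions, closes up. It is a relatively open rational polyhedral cone. It remains to see that each of its points comes from a manifold of type $\mathfrak t$.

The $2$-skeleton of $P_S$ is simply connected. So such a length function determines new positions for the vertices of $P_S$, up to translation. These define a continuous piecewise linear function on the normal fan of $P_S$. The function is strictly convex across every wall, because the lengths are positive. It is thus the support function of a polytope with the same normal fan.

We glue the new polytopes as in $X$. Their tangent cones along all faces are unchanged. So the local cones of $X$ provide charts for the glued space, and the transition maps have the same linear parts as those of $X$. The result is a closed tropical manifold of type $\mathfrak t$. It is canonically polarized by Lemma \ref{lem:polytopes}, and it has volume $v$ by \eqref{eq:volume}.
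\end{proof}

\subsection{Manifolds with a prescribed local cone}

\begin{thm}\label{thm:existence}
Let $\M$ be a loop-free matroid. Then $L_\M$ is a local cone of a closed submanifold $X$ of a tropical abelian variety. If $\M$ is connected, then $X$ is canonically polarized.
\end{thm}

\begin{proof}
We may assume that $\M$ has rank $r\geq2$. Let $E=\{0,\dots,n\}$. For $m\in\Z^n$, put $m_0=0$ and
\[
g(m)=\sum_{0\leq i<j\leq n}(m_i-m_j)^2=\tfrac12\langle m,Hm\rangle\ ,
\]
where $H$ is a positive definite symmetric integer matrix. The hyperplanes $m_i-m_j\in\Z$ cut $\R^n$ into unimodular simplices, called alcoves. The vertices of an alcove are distinct modulo $2\Z^n$. Interpolating each square in $g$ linearly gives a convex function whose domains of linearity are the alcoves. So for $x\in\R^n$, the points $m\in\Z^n$ that minimize $g(m)+\langle m,x\rangle$ are vertices of one alcove. By periodicity and compactness, there is a $\delta>0$, independent of $x$, such that the same holds for the points $m$ that come within $\delta$ of the minimum.

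Choose a function $\epsilon\colon E\times(\Z/2)^n\to(0,\delta)$ whose values, together with $1$, form a linearly independent family over $\Q$. For $e\in E$ and $m\in\Z^n$, define
\[
f_{e,m}(x)=g(m)+\epsilon(e,m)+\langle m,x\rangle\ .
\]
Let $\widetilde X\subseteq\R^n$ be the closed set of those $x$ such that, for every circuit $C$ of $\M$, the minimum of $f_{e,m}(x)$ over $(e,m)\in C\times\Z^n$ is attained at least twice. For $l\in2\Z^n$ we have
\[
f_{e,m}(x+Hl)=f_{e,m+l}(x)-g(l)-\langle l,x\rangle\ .
\]
So $\widetilde X$ descends to $A=\R^n/2H\Z^n$. The form $H^{-1}$ makes $A$ a tropical abelian variety, and $\frac12\langle H^{-1}x,x\rangle$ defines a positive integral potential on every closed submanifold of $A$.

We show that $\widetilde X$ is a tropical manifold near a given point $x\in\widetilde X$. For $e\in E$, let $I_e$ be the set of pairs $(e,m)$ for which $f_{e,m}(x)$ is minimal among all $m$. Let $I=\bigcup_eI_e$ and $F=(f_i)_{i\in I}\colon\R^n\to\R^I$. By the choice of $\delta$, all $m$ that occur in $I$ are vertices of one alcove.

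Replacing each $e$ by the series class $I_e$ gives a loop-free matroid $\M'$ on $I$. Its circuits are the sets $\bigcup_{e\in C}I_e$, and it has the same nullity $n+1-r$ as $\M$. Near $x$ we have
\[
\widetilde X=F^{-1}(\widetilde L_{\M'})\ .
\]
Let $W\subseteq\R^I$ be spanned by the indicator vectors of the level sets of $w=F(x)$. By the circuit description, $W$ lies in the lineality space of $\LC_w\widetilde L_{\M'}$.

Choose a spanning tree on each level set. The edges of this forest give a basis of the lattice dual to $\Z^I/(W\cap\Z^I)$. An edge from $(e,m)$ to $(e',m')$ pulls back under $F$ to the covector $m-m'$. These covectors are linearly independent. Indeed, the elements of $I$ are distinct in $E\times(\Z/2)^n$, so a rational relation among the covectors would combine the equations $f_{e,m}(x)=f_{e',m'}(x)$ into a nontrivial rational relation between $1$ and the values of $\epsilon$.

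Linearly independent edge vectors of a unimodular simplex are part of a lattice basis. So the linear part of $F$ induces a surjection $\Z^n\to\Z^I/(W\cap\Z^I)$. It follows that $\LC_x\widetilde X$ is the product of a vector space with $(\LC_w\widetilde L_{\M'})/W$. By \ref{L1} and \ref{L3}, this is a tropical linear space. Its codimension in $\R^n$ is $n+1-r$, so its dimension is $r-1$.

It remains to arrange that $L_\M$ occurs. Fix an alcove with vertices $v_0,\dots,v_n$, and a point $x_0$ at which all these vertices minimize $g(m)+\langle m,x_0\rangle$. Choose the values $\epsilon(e,v_e)$ very close to $0$, and all other values of $\epsilon$ close to $\delta/2$. There is a unique point $x_1$ at which the $n+1$ functions $f_{e,v_e}$ agree, and it is close to $x_0$. At $x_1$ we therefore have $I_e=\{(e,v_e)\}$ and $\M'=\M$. The map $F$ induces an integral affine isomorphism $\R^n\to\R^E/\R\mathbf1$ that sends $x_1$ to $0$. Hence $x_1\in\widetilde X$ and $\LC_{x_1}\widetilde X\cong L_\M$.

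Let $X$ be the connected component of the image of $\widetilde X$ in $A$ that contains $x_1$. It is a closed projective tropical manifold. If $\M$ is connected, then $x_1$ is a vertex, and $X$ is canonically polarized by Corollary \ref{cor:big}.
\end{proof}

\end{document}
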